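# Kobayashi isometries of strongly pseudoconvex domains and of infinite-dimensional Teichmüller spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every distance-preserving map between bounded $C^2$ strongly pseudoconvex domains in $\mathbb C^n$, for the Kobayashi or the Carathéodory distance, is biholomorphic or anti-biholomorphic. This answers a question of Seshadri and Verma. The main tool is a local form of Antonakoudis's complexification of isometric discs. As a second application, we extend Royden's theorem to all surjective isometries of infinite-dimensional Teichmüller spaces.

## 1. Introduction

An *isometry* is a distance-preserving map; no smoothness is assumed. A map is *±holomorphic* if it is holomorphic or antiholomorphic. The map $(z,w)\mapsto(z,\bar w)$ of the bidisc shows that Kobayashi isometries need not be ±holomorphic.

Seshadri and Verma [SV] asked whether Kobayashi and Carathéodory isometries between strongly pseudoconvex domains are ±holomorphic. The best previous results are as follows.

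- If the isometry is $C^1$ up to the boundary, then its boundary map is CR or anti-CR [SV].
- Gaussier and Seshadri [GS] gave a positive answer for $C^3$ strongly convex domains. They recorded the strongly pseudoconvex case as open, even in equal dimensions.
- Antonakoudis [An] treated strictly convex domains, as did Edigarian (see the account in [Ch]).
- Recent work covers bounded symmetric domains [LW], the diamond and the symmetrized bidisc [Ed1, Ed2], and certain two-dimensional Lempert manifolds [Ch, Gu].

In the last three items, any two points lie on a complex geodesic. This fails in general strongly pseudoconvex domains.

**Theorem A.** *Let $\Omega,\Omega'\subset\mathbb C^n$, $n\ge2$, be bounded strongly pseudoconvex domains with $C^2$ boundary. Every isometry $F:\Omega\to\Omega'$ for the Kobayashi distance is a biholomorphism or an anti-biholomorphism onto $\Omega'$. The same holds for the Carathéodory distance and for the inner Carathéodory distance.*

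Combined with the Wong–Rosay theorem, this shows that such a domain with noncompact isometry group is biholomorphic to the ball. Kim and Krantz [KK] proved that for the Kobayashi distance and $C^{2,\epsilon}$ boundaries. When $\dim\Omega'>\dim\Omega\ge 2$, we prove ±holomorphy only outside a compact set (Theorem 4.1).

Our second result concerns Teichmüller spaces $T(X)$. In finite dimensions, Royden [Ro] and Earle–Kra [EK] determined all surjective isometries. In infinite dimensions, Earle–Gardiner [EG] determined the *biholomorphic* ones for bordered surfaces of finite topological type, and Markovic [Ma] did so in general. We remove the assumption of holomorphy.

**Theorem B.** *Let $X,Y$ be hyperbolic Riemann surfaces with infinite-dimensional Teichmüller spaces. Every surjective isometry $T(X)\to T(Y)$ is ±holomorphic. Hence it is induced by a quasiconformal homeomorphism between $X$ and $Y$, possibly orientation reversing.*

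This includes the universal Teichmüller space.

**Method.** Antonakoudis [An] extends an isometric disc holomorphically along each real geodesic and assembles the extensions into a holomorphic map of the bidisc. His final rigidity argument needs the whole disc, and it fails in infinite dimensions.

For Theorem A we prove a rigidity theorem that needs only a small piece of the disc (§3). We apply it near the boundary (§4) and reach the interior by a degree argument (§5). For Theorem B, complexification supplies a derivative at every point and prevents its type from changing (§6).

**Notation.** $\Delta$ is the unit disc, with Poincaré distance $\rho$ normalized by $\rho(0,r)=\operatorname{artanh}r$. The unit ball is $\mathbb B$. We write $k_\Omega$ and $c_\Omega$ for the Kobayashi and Carathéodory distances, and $\delta_\Omega$ for the Euclidean distance to $\partial\Omega$. A *complex geodesic* is a holomorphic isometry $(\Delta,\rho)\to(\Omega,k_\Omega)$.

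## 2. Complexifying geodesics

We use Bernstein's theorem [AR]. Let $u$ be a function on $[-a,a]^2$. Suppose all the functions $u(\cdot,t)$ and $u(s,\cdot)$ extend holomorphically, with a common bound, to a fixed complex neighbourhood of $[-a,a]$. Then $u$ is real-analytic on $(-a,a)^2$.

The next lemma is the first step of [An], in the form we need.

**Lemma 2.1.** *Let $W$ be a bounded domain in a complex Banach space in which any two points lie on a complex geodesic. Let $D=\{|\zeta|<r\}$, $0<r\le1$, and let $f:(D,\rho)\to(W,k_W)$ be an isometry. Suppose any two points of $f(D)$ are joined by a unique geodesic segment in $W$. Then:*

1. *For every hyperbolic line $\gamma$ meeting $D$, there is a complex geodesic $\varphi_\gamma:\Delta\to W$ with $\varphi_\gamma=f$ on $\gamma\cap D$.*
2. *For every continuous linear functional $\ell$, the function $\ell\circ f$ is real-analytic.*

*Proof.* (1) Take $a\neq b$ in $\gamma\cap D$ and a complex geodesic $\varphi$ through $f(a)$ and $f(b)$. After precomposing with an automorphism, $\varphi(a)=f(a)$ and $\varphi(b)=f(b)$. Uniqueness of geodesics gives $\varphi=f$ on the segment $[a,b]$. By the identity theorem, $\varphi$ does not change when the segment is enlarged.

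(2) After a Möbius change of variable and shrinking $D$, it suffices to work near $0$. Put
$$\kappa(s,t)=\frac{s+it}{1+\sqrt{1-s^2-t^2}}.$$
For real $(s,t)$ this is the real-analytic diffeomorphism from the Klein model to $\Delta$, so it sends chords to hyperbolic lines. For complex $s,t$ of modulus less than $1/4$, it is holomorphic with values in $\Delta$.

Consider $\ell\circ f\circ\kappa$ on a small real square. On each horizontal or vertical segment it equals some $\ell\circ\varphi_\gamma\circ\kappa$. It therefore extends holomorphically to the disc of radius $1/4$, with bound $\sup_W|\ell|$. Bernstein's theorem applies. ∎

## 3. A local rigidity theorem in strongly convex domains

In this section $C\subset\mathbb C^n$ is a bounded strongly convex domain with $C^2$ boundary.

### Standard facts

**(F1)** (Lempert; see [Ab, §§2.3, 2.6].) We have $c_C=k_C$, and $k_C$-balls are convex. There is a complex geodesic through any two points, and through any point in any complex direction.

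By the Schwarz lemma, it follows that a holomorphic map $\Delta\to C$ preserving the distance between one pair of distinct points has a holomorphic left inverse. Such a map is therefore a complex geodesic.

**(F2)** ([Ab, §2.3].) Let $\Omega$ be a bounded $C^2$ strongly pseudoconvex domain, $o\in\Omega$ and $\varepsilon>0$. There are constants $M,M_\varepsilon$ such that
$$\left|k_\Omega(o,x)+\tfrac12\log\delta_\Omega(x)\right|\le M\quad\text{for all }x,$$
$$k_\Omega(x,y)\ge-\tfrac12\log\delta_\Omega(x)-\tfrac12\log\delta_\Omega(y)-M_\varepsilon\quad\text{if }|x-y|\ge\varepsilon.$$

We also use the standard scaling method. On $\mathbb B$, put
$$P(z)=\frac{1-|z|^2}{|1-z_1|^2}.$$

**Lemma 3.1 (scaling).** *Let $x_j\in C$ tend to $p\in\partial C$, and let $V$ be a Euclidean ball centred at $p$. There are injective holomorphic maps $\tau_j:\mathbb B\to\mathbb C^n$ with $\tau_j(0)=x_j$ and the following properties.*

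1. *For compact $K\subset\mathbb B$, we have $\tau_j(K)\subset C\cap V$ for large $j$, and $\tau_j\to p$ uniformly on $K$.*
2. *Both $k_C(\tau_jz,\tau_jw)$ and $k_{C\cap V}(\tau_jz,\tau_jw)$ converge locally uniformly to $k_{\mathbb B}(z,w)$.*
3. *$\delta_C(\tau_jz)/\delta_C(x_j)\to P(z)$ locally uniformly.*
4. *For each $R$ there is a compact $K\subset\mathbb B$ such that, for large $j$, the set $\tau_j(K)$ contains the $k_C$-ball of radius $R$ about $x_j$.*

*Proof.* Let $\delta_j=\delta_C(x_j)$. Choose convergent unitary affine coordinate systems $(z_1,z')$, centred at the boundary points nearest to $x_j$, in which $x_j=(\delta_j,0)$. Near the origin, $C$ is given by $\operatorname{Re}z_1>R_j(\operatorname{Im}z_1,z')$. The functions $R_j$ converge in $C^2$, and $R_j(0)=0$, $dR_j(0)=0$.

Put $A_j(z)=(z_1/\delta_j,z'/\sqrt{\delta_j})$. By Taylor's formula, $A_jC$ and $A_j(C\cap V)$ converge in the local Hausdorff topology to
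$$\Sigma=\{u>0\},\qquad u(w)=\operatorname{Re}w_1-Q_0(w'),$$
where $Q_0$ is a positive definite real quadratic form. Also $\delta_C(A_j^{-1}w)/\delta_j\to u(w)$ locally uniformly on $\Sigma$.

Write $Q_0(w')=|Tw'|^2+\operatorname{Re}b(w')$, with $T$ complex-linear and invertible and $b$ a complex quadratic form. The equations
$$w_1-b(w')=\frac{1+z_1}{1-z_1},\qquad Tw'=\frac{z'}{1-z_1}$$
define a biholomorphism $\Theta:\mathbb B\to\Sigma$ with $\Theta(0)=(1,0)$ and $u\circ\Theta=P$. Set $\tau_j=A_j^{-1}\circ\Theta$. This gives (1) and (3).

Kobayashi distances converge locally uniformly under local Hausdorff convergence of convex domains containing no complex lines [Zi, §4]. This gives (2).

For (4), let $K$ be the closed $k_{\mathbb B}$-ball of radius $R+1$ about $0$. By (2), the $k_C$-ball of radius $R$ about $x_j$ misses $\tau_j(\partial K)$ for large $j$. Being connected, it lies in $\tau_j(K)$. ∎

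Suppose $\varphi_j$ are complex geodesics of $C$ with $k_C(\varphi_j(0),x_j)$ bounded. By (2), (4) and Montel's theorem, a subsequence of $\tau_j^{-1}\varphi_j$ converges locally uniformly to a complex geodesic of $\mathbb B$. Recall that the complex geodesics of $\mathbb B$ parametrize its intersections with complex affine lines.

The next lemma is a $C^2$ variant of results of Huang and of [BFW] on nearly tangential discs.

**Lemma 3.2 (small discs).** *In the setting of Lemma 3.1, let $\varphi_j$ be complex geodesics of $C$ such that $\tau_j^{-1}\varphi_j$ converges locally uniformly to a complex geodesic $\varphi_\infty$. If $P\circ\varphi_\infty$ is bounded, then $\varphi_j(\Delta)\subset V$ for large $j$.*

*Proof.* Suppose $y_j=\varphi_j(\zeta_j)\notin V$ along a subsequence. By Lemma 3.1(1), $|\zeta_j|\to1$. Fix $r\in(0,1)$, and put $u_j=\varphi_j(0)$ and $z_j=\varphi_j(r\zeta_j/|\zeta_j|)$.

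Let $\varepsilon$ be half the radius of $V$. For large $j$ we have $|z_j-y_j|\ge\varepsilon$, so (F2) gives
$$\rho(0,r)=k_C(u_j,y_j)-k_C(z_j,y_j)\le\tfrac12\log\frac{\delta_C(z_j)}{\delta_C(u_j)}+2M+M_\varepsilon.$$
By Lemma 3.1(3), the upper limit of the ratio is at most $\sup(P\circ\varphi_\infty)/P(\varphi_\infty(0))$. Thus $\rho(0,r)$ is bounded independently of $r$, which is absurd. ∎

**Lemma 3.3.** *If $\varphi,\psi:\Delta\to C$ are holomorphic and $(\varphi+\psi)/2$ is a complex geodesic, then $\varphi=\psi$. Moreover, geodesic segments in $(C,k_C)$ are determined by their endpoints.*

*Proof.* A complex geodesic is proper, so its radial limits lie in $\partial C$. By strict convexity, $\varphi$ and $\psi$ have the same radial limits almost everywhere. Hence they are equal.

Now suppose $z,z'$ are both at distance $s>0$ from $x$ and at distance $k_C(x,y)-s$ from $y$. By convexity of balls and the triangle inequality, $(z+z')/2$ is also at distance exactly $s$ from $x$. Choose complex geodesics with
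$$\varphi(0)=\psi(0)=x,\qquad \varphi(\tanh s)=z,\qquad\psi(\tanh s)=z'.$$
Their average is a complex geodesic by (F1). Hence $z=z'$. ∎

**Lemma 3.4 (parallel geodesics).** *Let $\varphi,\psi$ be complex geodesics of $C$ with $\sup_{-1<t<1}k_C(\varphi(t),\psi(t))<\infty$. Then $\psi(\Delta)\subset\varphi(\Delta)$.*

*Proof.* We first show that
$$k_C(\psi(t),\varphi(\Delta))\to0\quad\text{as }t\to\pm1. \tag{3.1}$$
Take $t_j\to\pm1$ and put $m_j(\zeta)=(\zeta+t_j)/(1+t_j\zeta)$. Pass to a subsequence and scale at $x_j=\varphi(t_j)$. We may assume that $\tau_j^{-1}\varphi m_j$ and $\tau_j^{-1}\psi m_j$ converge to complex geodesics $\varphi_\infty$ and $\psi_\infty$ of $\mathbb B$.

These limits stay at bounded distance along $(-1,1)$. They therefore share two distinct boundary points, and so lie in the same complex line. Thus $\psi_\infty(0)=\varphi_\infty(\zeta_0)$ for some $\zeta_0\in\Delta$. Hence $k_C(\psi(t_j),\varphi(m_j\zeta_0))\to0$, which proves (3.1).

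Let $\pi:C\to\Delta$ be a holomorphic left inverse of $\varphi$. Put $\eta=\varphi\circ\pi\circ\psi$ and $\chi=(\psi+\eta)/2$. Since $\varphi\circ\pi$ is a 1-Lipschitz retraction onto $\varphi(\Delta)$, (3.1) gives $k_C(\psi(t),\eta(t))\to0$. By convexity of balls, also $k_C(\psi(t),\chi(t))\to0$ as $t\to\pm1$. Therefore
$$e(t)=\rho(-t,t)-k_C(\chi(-t),\chi(t))\longrightarrow0\quad\text{as }t\to1.$$
Because $\chi$ is 1-Lipschitz, $e$ is nonnegative and nondecreasing on $(0,1)$. So $e\equiv0$, and $\chi$ is a complex geodesic. Lemma 3.3 gives $\psi=\eta$. ∎

**Theorem 3.5 (local rigidity).** *Let $D=\{|\zeta|<r\}$, with $0<r\le 1$. Every isometry $f:(D,\rho)\to(C,k_C)$ is ±holomorphic.*

*Proof.* Lemma 2.1 applies, by (F1) and Lemma 3.3. So near $0$,
$$f(\zeta)=\sum_{m\ge0} H_m(\zeta,\bar\zeta),$$
where $H_m:\mathbb C^2\to\mathbb C^n$ is a homogeneous polynomial of degree $m$.

*Extension to the bidisc.* Let $\varphi_\theta$ be the complex geodesic attached to the diameter $e^{i\theta}(-1,1)$. Then
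$$\varphi_\theta(\lambda e^{i\theta})=\sum_m H_m(e^{i\theta},e^{-i\theta})\lambda^m \tag{3.2}$$
for small real $\lambda$, hence for all $\lambda\in\Delta$. By Cauchy's estimates, $|H_m(e^{i\theta},e^{-i\theta})|\le\sup_{z\in C}|z|$. Homogeneity extends this bound to the unit torus, and the maximum principle extends it to the closed bidisc.

Thus $\Phi=\sum H_m$ is holomorphic on $\Delta^2$. By (3.2), $\Phi(\zeta,\bar\zeta)=f(\zeta)$ on $D$.

Every $(z,w)$ with $|z|=|w|<1$ has the form $\lambda(e^{i\theta},e^{-i\theta})$, so $\Phi$ maps it into $C$. The Poisson formula and convexity now give $\Phi(\Delta^2)\subset C$.

Let $\sigma_\gamma$ be the reflection in a hyperbolic line $\gamma$ meeting $D$. Then
$$\varphi_\gamma(z)=\Phi\big(z,\overline{\sigma_\gamma(z)}\big)\qquad\text{for all }z\in\Delta, \tag{3.3}$$
because both sides are holomorphic and agree on $\gamma\cap D$.

*Rigidity.* For $a\in(-r,r)$, let $\gamma_a$ be the line perpendicular to $(-1,1)$ at $a$. By (3.3), for every $t\in(-1,1)$,
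$$k_C(\varphi_{\gamma_a}(t),\varphi_{\gamma_0}(t))\le\rho(\sigma_{\gamma_a}(t),\sigma_{\gamma_0}(t))=2\rho(0,a).$$
Lemma 3.4 gives $\varphi_{\gamma_a}(\Delta)\subset\varphi_{\gamma_0}(\Delta)$. The lines $\gamma_a$ cover $D$, so $f(D)\subset\varphi_{\gamma_0}(\Delta)$.

The map $\varphi_{\gamma_0}^{-1}\circ f:D\to\Delta$ preserves $\rho$. It is therefore the restriction of an automorphism of $\Delta$ or of its conjugate. ∎

## 4. Holomorphy near the boundary

We use the following form of the embedding and exposing theorems of Fornæss and Diederich–Fornæss–Wold.

**(F3)** ([BFW, Theorem 2.6].) Let $\Omega\subset\mathbb C^n$ be a bounded $C^2$ strongly pseudoconvex domain and $p\in\partial\Omega$. After a biholomorphic change of $\Omega$ that extends to a $C^2$ diffeomorphism of $\overline\Omega$, we have
$$C\cap V\subset\Omega\subset C.$$
Here $C$ is a bounded $C^2$ strongly convex domain, and $V$ is a ball centred at $p\in\partial C$.

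Call a distance $d$ on $\Omega$ *admissible* if $c_\Omega\le d\le k_\Omega$. The three distances in Theorem A are admissible. An admissible distance dominates a positive multiple of the Euclidean distance, and is locally dominated by a multiple of it.

In the coordinates of (F3), the equality $c_C=k_C$ gives
$$k_C\le d\ \text{ on }\Omega,\qquad d\le k_{C\cap V}\ \text{ on }C\cap V. \tag{4.1}$$
Also $\delta_\Omega=\delta_C$ near $p$. By compactness of $\partial\Omega$, the first estimate of (F2) therefore holds for every admissible distance.

**Theorem 4.1.** *Let $\Omega\subset\mathbb C^n$ and $\Omega'\subset\mathbb C^N$, $N\ge n\ge2$, be bounded $C^2$ strongly pseudoconvex domains with admissible distances $d,d'$. For every isometry $F:(\Omega,d)\to(\Omega',d')$, there is a compact $K\subset\Omega$ such that $\Omega\setminus K$ is connected and $F$ is ±holomorphic on it.*

*Proof.* The map $F$ is locally Lipschitz in the Euclidean sense. The first estimate of (F2), with base points $o$ and $F(o)$, shows that
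$$\delta_{\Omega'}(F(x))/\delta_\Omega(x)\ \text{ is bounded above and away from }0. \tag{4.2}$$

Suppose there are points $x_j\to p\in\partial\Omega$ such that $F$ is not ±holomorphic on any neighbourhood of $x_j$. We derive a contradiction, passing to subsequences freely.

**Step 1: scaling.** By (4.2), we may assume $F(x_j)\to p'\in\partial\Omega'$. Apply (F3) at $p$ and $p'$ to get $C,V$ and $C',V'$. Let $\tau_j,\tau_j'$ be the scaling maps at $x_j$ and $F(x_j)$, and put
$$F_j=(\tau_j')^{-1}\circ F\circ\tau_j.$$
By Lemma 3.1 and (4.1), $F_j$ is defined on any given compact subset of $\mathbb B^n$ for large $j$. Moreover,
$$k_{\mathbb B^N}(F_jz,F_jw)\to k_{\mathbb B^n}(z,w)$$
locally uniformly. By the Arzelà–Ascoli argument, we may assume $F_j$ converges locally uniformly to an isometry $F_\infty:\mathbb B^n\to\mathbb B^N$ with $F_\infty(0)=0$.

Such a map is complex-linear or antilinear. Indeed, it maps radii to radii, so the distance formula gives
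$$|1-t\langle F_\infty z,F_\infty w\rangle|=|1-t\langle z,w\rangle|\qquad(0\le t\le1).$$
Thus it preserves $\operatorname{Re}\langle z,w\rangle$ and $|\langle z,w\rangle|$. It is therefore real-linear with $F_\infty(iz)=\pm iF_\infty(z)$, and the sign is constant by continuity.

Conjugating the target if necessary, assume $F_\infty$ is complex-linear. By (4.2) and Lemma 3.1(3),
$$P\circ F_\infty\le \text{const}\cdot P. \tag{4.3}$$

**Step 2: a test disc.** A locally Lipschitz map whose derivative is complex-linear almost everywhere is holomorphic. So there are points $a_j\to0$ at which $F_j$ is differentiable and $dF_j(a_j)$ is not complex-linear.

Since $n\ge2$, the space $\mathbb C^n$ has a basis of unit vectors $v$ with $|v_1|<1$. We may assume that, for one fixed such $v$,
$$dF_j(a_j)\text{ is not complex-linear on }\mathbb Cv. \tag{4.4}$$

Let $\varphi_j$ be a complex geodesic of $C$ with $\varphi_j(0)=\tau_j(a_j)$, tangent there to $d\tau_j(a_j)v$. We may assume $\tau_j^{-1}\varphi_j\to\varphi_\infty$. The image of $\varphi_\infty$ is $\mathbb B^n\cap\mathbb Cv$, on which $P\le(1-|v_1|)^{-2}$.

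By Lemma 3.2, $\varphi_j(\Delta)\subset C\cap V$ for large $j$. By (4.1), $\varphi_j$ is then an isometry into $(\Omega,d)$.

Hence $f_j=F\circ\varphi_j$ is an isometry into $(\Omega',d')$, and is 1-Lipschitz into $(C',k_{C'})$. The maps $(\tau_j')^{-1}f_j$ converge to the complex geodesic $f_\infty=F_\infty\circ\varphi_\infty$. By (4.3), $P\circ f_\infty$ is bounded.

**Step 3: for large $j$, the map $f_j$ is a $k_{C'}$-isometry on $D=\{|\zeta|<1/2\}$.** Otherwise, along a subsequence, $f_j$ strictly decreases the distance between two points of $D$. Let $\alpha_j,\beta_j$ be the points where the hyperbolic line through them meets the circle $|\zeta|=3/4$. Since $f_j$ is 1-Lipschitz,
$$k_{C'}(f_j(\alpha_j),f_j(\beta_j))<\rho(\alpha_j,\beta_j). \tag{4.5}$$
These lines meet $D$, so we may assume $\alpha_j\to\alpha$ and $\beta_j\to\beta$ with $\alpha\ne\beta$.

Choose complex geodesics $\psi_j$ of $C'$ with $\psi_j(0)=f_j(\alpha_j)$ and $\psi_j(t_j)=f_j(\beta_j)$. The $t_j$ stay in a compact subset of $\Delta$. A subsequence of $(\tau_j')^{-1}\psi_j$ converges to a complex geodesic through the distinct points $f_\infty(\alpha)$ and $f_\infty(\beta)$. Its image is therefore $f_\infty(\Delta)$, on which $P$ is bounded.

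By Lemma 3.2, $\psi_j(\Delta)\subset C'\cap V'$ for large $j$. Then (4.1) gives
$$\rho(\alpha_j,\beta_j)=d'(f_j(\alpha_j),f_j(\beta_j))\le\rho(0,t_j)=k_{C'}(f_j(\alpha_j),f_j(\beta_j)),$$
contradicting (4.5).

**Step 4: conclusion.** By Theorem 3.5, $f_j|_D$ is ±holomorphic for large $j$. Since $(\tau_j')^{-1}f_j$ converges to a nonconstant holomorphic map, $f_j|_D$ is holomorphic for large $j$. The chain rule at $0$ now contradicts (4.4).

Thus $F$ is locally ±holomorphic outside $K=\{x\in\Omega:\delta_\Omega(x)\ge\varepsilon\}$ for small $\varepsilon$. Since $\Omega$ is pseudoconvex and $n\ge2$, its boundary is connected, and so is the collar $\Omega\setminus K$. An injective map cannot be both holomorphic and antiholomorphic on an open set. Hence the type of $F$ is constant on the collar. ∎

## 5. Proof of Theorem A

We have no control of geodesics deep inside $\Omega$, so we use a topological argument. It is in the spirit of Newman's theorem on periodic homeomorphisms and of the Lipschitz case of the Hilbert–Smith conjecture [RS].

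**Lemma 5.1.** *Let $d$ be an admissible distance on a bounded domain $\Omega\subset\mathbb C^n$. A surjective isometry $h$ of $(\Omega,d)$ that is the identity outside a compact set $K$ is the identity.*

*Proof.* Extend $h$ by the identity to $\mathbb C^n$. The comparison of $d$ with the Euclidean distance shows that the iterates $h^m$, $m\in\mathbb Z$, have a common local Lipschitz constant near $K$. They are the identity off $K$, so they are uniformly Lipschitz on $\mathbb C^n$. By Arzelà–Ascoli, their closure $\Gamma$ is a compact abelian group of uniformly Lipschitz homeomorphisms, all equal to the identity off $K$.

Suppose $\Gamma$ is nontrivial. Then its Pontryagin dual has a nonzero homomorphism to a Prüfer group $\mathbb Z(p^\infty)$, for some prime $p$: map a cyclic subgroup onto $\mathbb Z/p$ and extend by divisibility. Dualizing, $\Gamma$ has a nontrivial closed subgroup $\Gamma_0$ isomorphic to $\mathbb Z/p^k$ or to the $p$-adic integers. Every finite $\Gamma_0$-orbit has cardinality a power of $p$.

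Using Haar probability measure, define
$$S(x)=\int_{\Gamma_0}g(x)\,dg.$$
This map is Lipschitz, equals the identity off $K$, and satisfies $S\circ g=S$ for $g\in\Gamma_0$. In particular it has degree $1$.

By the area formula, $S^{-1}(y)$ is finite for almost every $y$. For such $y$, the local degrees of $S$ at the points of $S^{-1}(y)$ sum to $1$. Each $g\in\Gamma_0$ preserves orientation, so the local degree is constant on orbits.

Reducing modulo $p$, we see that $S^{-1}(y)$ contains a point $x$ fixed by $\Gamma_0$. Then $y=S(x)=x$. Thus $\Gamma_0$ fixes almost every point and is trivial, a contradiction. ∎

*Proof of Theorem A.* The map $F$ is continuous and injective, and it is proper by (4.2). By invariance of domain it is a homeomorphism onto $\Omega'$.

Apply Theorem 4.1. After conjugating $\Omega'$ if necessary, $F$ is holomorphic on the connected set $\Omega\setminus K$. Then $F^{-1}$ is holomorphic on the connected set $\Omega'\setminus F(K)$.

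Embed the Stein manifold $\Omega'$ as a closed submanifold of some $\mathbb C^m$. By Hartogs' theorem, $F|_{\Omega\setminus K}$ extends to a holomorphic map $G:\Omega\to\mathbb C^m$. The identity theorem, applied to the entire functions vanishing on $\Omega'$, gives $G(\Omega)\subset\Omega'$.

In the same way, $F^{-1}|_{\Omega'\setminus F(K)}$ extends to a holomorphic map $G':\Omega'\to\Omega$. By the identity theorem, $G$ and $G'$ are mutually inverse.

Each of the three distances is invariant under biholomorphisms. So $G^{-1}\circ F$ is a surjective isometry of $\Omega$ equal to the identity off $K$. Lemma 5.1 gives $F=G$. ∎

## 6. Proof of Theorem B

Here $T(X)$ is the usual quasiconformal Teichmüller space, with homotopies taken relative to the ideal boundary. Write $X_x$ for the surface represented by $x\in T(X)$. Let $Q(X)$ be the Banach space of integrable holomorphic quadratic differentials on $X$. We use the following known facts; [GL] is a general reference.

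**(T1)** $T(X)$ is a bounded domain in a complex Banach space, and its Teichmüller distance $d$ is its Kobayashi distance. The tangent space at $x$, with the Teichmüller norm $\|\cdot\|_x$, is $Q(X_x)^*$. These norms vary continuously, uniformly on unit vectors, and $d$ is their length metric [OB]. Consequently
$$d(y,z)=(1+o(1))\|y-z\|_x\qquad\text{as }y,z\to x.$$

**(T2)** Any two points lie on a complex geodesic [EKK].

**(T3)** For $0\neq q\in Q(X_x)$, the *Teichmüller disc* $\varphi_q(\zeta)=[\zeta\bar q/|q|]$ centred at $x$ is a complex geodesic. Any two of its points are joined by a unique geodesic segment in $T(X)$. This holds because the extremal Beltrami coefficient between them is uniquely extremal and has constant modulus [EKK].

**(T4)** The union of the Teichmüller discs centred at $x$ contains an open dense set, the set of Strebel points [La].

**(T5)** Every biholomorphism between infinite-dimensional Teichmüller spaces is induced by a quasiconformal homeomorphism [Ma].

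Let $F:T(X)\to T(Y)$ be a surjective isometry. It preserves uniqueness of geodesic segments. So by (T2) and (T3), Lemma 2.1 applies to every map $F\circ\varphi_q$.

**Lemma 6.1.** *For each $x\in T(X)$ there is a surjective real-linear isometry $L_x$ between the tangent spaces at $x$ and $F(x)$ with the following property. If $c:[0,\varepsilon)\to T(X)$ starts at $x$ and is differentiable at $0$, then $(F\circ c)'(0)=L_xc'(0)$.*

*Proof.* Let $A$ be the set of initial velocities $v=c'(0)$ of those curves for which $F\circ c$ is also differentiable at $0$. Put $Lv=(F\circ c)'(0)$. Applying (T1) to two such curves gives $\|Lv-Lw\|=\|v-w\|$. So $L$ is well defined and isometric on $A$.

Suppose $v\in Q(X_x)^*$ attains its norm, say $v(q)=\|v\|$ with $\|q\|=1$. By Hahn–Banach, $v$ is represented by the Beltrami differential $\|v\|\bar q/|q|$. So $v$ is the initial velocity of $t\mapsto\varphi_q(\|v\|t)$. By Lemma 2.1(1), $F\circ\varphi_q$ agrees on $(-1,1)$ with a holomorphic map. Hence $v\in A$.

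By the Bishop–Phelps theorem, $A$ is dense. The same argument for $F^{-1}$ shows that $L(A)$ is dense. So $L$ extends to a surjective isometry $L_x$ fixing $0$, which is real-linear by the Mazur–Ulam theorem.

Finally, let $c'(0)=v$ be arbitrary. For every $w\in A$, (T1) gives
$$\limsup_{t\downarrow0}\left\|\frac{F(c(t))-F(x)}t-L_xv\right\|\le2\|v-w\|.$$
Letting $w\to v$ finishes the proof. ∎

The next proposition adapts two ideas from the complex-linear theory. One is the use of Fréchet differentiability in [EG]. The other is Plotkin–Rudin equimeasurability, as used in [Ma].

**Proposition 6.2.** *If $Q(X)$ and $Q(Y)$ are infinite-dimensional, every surjective real-linear isometry $L:Q(X)^*\to Q(Y)^*$ is complex-linear or antilinear.*

*Proof.* **Passing to the predual.** Identify complex duals with real duals by taking real parts. The space $Q(X)$ is separable. It is a dual space by the Dixmier–Ng theorem, since its closed unit ball is compact under locally uniform convergence.

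We use two facts from [Ph, Chapter 5]. The unit ball of a separable dual space is the closed convex hull of its strongly exposed points. Also, a dual norm is Fréchet differentiable at $v\ne0$ exactly when $v$ strongly exposes a point of the unit ball, and that point is then the derivative.

Thus $Q(X)\subset Q(X)^{**}$ is the closed real span of the Fréchet derivatives of the norm of $Q(X)^*$. Surjective real-linear isometries preserve this description. So there is a surjective real-linear isometry $U:Q(X)\to Q(Y)$ with
$$\operatorname{Re}\,(Lv)(Uq)=\operatorname{Re}v(q).$$
It suffices to show that $U$ is complex-linear or antilinear.

**Equimeasurability.** Both surfaces are noncompact, so each carries a nowhere vanishing holomorphic quadratic differential. Dividing by it, we regard $Q(X)$ as a space of holomorphic functions in $L^1(X,m)$, where $m$ is a smooth positive area measure. We do the same for $Y$.

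Normalize arc length on the unit circle $\mathbb T$ so that $\int|\operatorname{Re}\lambda|\,d\lambda=1$. Put
$$\hat q(x,\lambda)=\operatorname{Re}(\lambda q(x)).$$
Then $q\mapsto\hat q$ is a real-linear isometry into $L^1(X\times\mathbb T)$.

Choose a dense sequence $q_0,q_1,\dots$ in $Q(X)$ with $\|q_0\|=1$. Give $X\times\mathbb T$ the probability measure $|\hat q_0|\,dm\,d\lambda$, which is equivalent to $dm\,d\lambda$. Consider the random sequence
$$R_X=(\hat q_j/\hat q_0)_{j\ge1}\in\mathbb R^{\mathbb N}.$$
Define a probability measure and $R_Y$ on $Y\times\mathbb T$ in the same way, using the $Uq_j$.

For a finite real combination $Z=\sum t_j(R_X)_j$ and $s\in\mathbb R$, we have
$$\mathbb E|s-Z|=\Big\|sq_0-\sum t_jq_j\Big\|.$$
The right side is unchanged by $U$. The second distributional derivative in $s$ of the left side is twice the law of $Z$. By the Cramér–Wold theorem, $R_X$ and $R_Y$ have the same law.

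The map $R_Y$ is continuous on the open set where its denominator is nonzero. Its image is therefore $\sigma$-compact, hence Borel, and contains $R_X(x,\lambda)$ for almost every $(x,\lambda)$. By density of the $q_j$, for each such $(x,\lambda)$ there are $y_\lambda\in Y$ and $c_\lambda\in\mathbb C\setminus\{0\}$ with
$$\operatorname{Re}(\lambda q(x))=\operatorname{Re}\big(c_\lambda\,(Uq)(y_\lambda)\big)\qquad\text{for all }q\in Q(X). \tag{6.1}$$

**Recovering complex lines.** By Fubini's theorem, almost every $x$ satisfies $q_0(x)\neq0$ and (6.1) for almost every $\lambda$. Fix such an $x$.

Since $Q(Y)$ is infinite-dimensional, it contains some $h\ne0$ such that both $U^{-1}h$ and $U^{-1}(ih)$ vanish at $x$. By (6.1), $h(y_\lambda)=0$ for all these $\lambda$. The zero set of $h$ is countable, so two real-independent values of $\lambda$ give the same point $y$. By real linearity there is a real-linear map $c:\mathbb C\to\mathbb C$ with
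$$\operatorname{Re}(\lambda q(x))=\operatorname{Re}\big(c(\lambda)\,(Uq)(y)\big)\qquad(\lambda\in\mathbb C,\ q\in Q(X)).$$

Taking norms of these functionals gives $|\lambda|\,\|\mathrm{ev}_x\|=|c(\lambda)|\,\|\mathrm{ev}_y\|$, where $\mathrm{ev}$ denotes evaluation and $\mathrm{ev}_x\neq0$. So $c(\lambda)=b\lambda$ or $c(\lambda)=b\bar\lambda$ for some $b\neq0$. Accordingly, either
$$q(x)=b\,(Uq)(y)\ \text{ for all }q,\qquad\text{or}\qquad q(x)=\overline{b\,(Uq)(y)}\ \text{ for all }q.$$

One alternative holds for uncountably many $x$. If it is the first, the holomorphic function $U^{-1}(iUq)-iq$ vanishes at all these points, hence identically. So $U$ is complex-linear. If it is the second, the same argument applies to $U^{-1}(iUq)+iq$, and $U$ is antilinear. ∎

*Proof of Theorem B.* By Lemma 6.1 and Proposition 6.2, each $L_x$ is complex-linear or antilinear. Put $\epsilon(x)=+1$ or $-1$ accordingly.

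We claim that $\epsilon$ is constant on each Teichmüller disc $\varphi$. Let $f=F\circ\varphi$. By Lemma 2.1(2), $\ell\circ f$ is real-analytic for every continuous linear functional $\ell$.

Suppose $\epsilon\circ\varphi=+1$ on a set of positive outer measure. Then $\bar\partial(\ell\circ f)$ vanishes on that set, hence on all of $\Delta$, for every $\ell$. At a point $\zeta$ with $\epsilon(\varphi(\zeta))=-1$, we would also have $\partial(\ell\circ f)=0$ for every $\ell$. This would give $L_{\varphi(\zeta)}\varphi'(\zeta)=0$, which is impossible. The case of the opposite sign is symmetric, so the claim holds.

By (T4), for any $x,x'\in T(X)$, some Teichmüller disc centred at $x$ meets one centred at $x'$. Thus $\epsilon$ is constant on $T(X)$. Composing, if necessary, with the canonical antiholomorphic isometry from $T(Y)$ to the Teichmüller space of the mirror surface, we may assume $\epsilon\equiv+1$.

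On every complex affine line, each $\ell\circ F$ is now locally Lipschitz and satisfies the Cauchy–Riemann equations. Since $F$ is bounded, it is holomorphic. The same applies to $F^{-1}$, and (T5) completes the proof. ∎
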